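\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage{url}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\scrD}{{\mathscr D}}
\newcommand{\scrF}{{\mathscr F}}
\newcommand{\scrG}{{\mathscr G}}
\newcommand{\scrM}{{\mathscr M}}
\newcommand{\scrT}{{\mathscr T}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Doubly decomposable hypersurfaces are algebraic]{Doubly decomposable hypersurfaces are algebraic}
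\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the algebraization theorem of Lie and Wirtinger from sums of curves to summands of any dimension. If a germ of a proper complex submanifold of $\bbC^g$ is a sum of nondegenerate germs in two ways that have no common refinement, then it is a hypersurface, and both the germ and its summands are algebraic in a commutative algebraic group of dimension $g$. The main step is a converse of Abel's theorem for submanifolds of arbitrary dimensions. The proof combines conormal geometry, the involutivity of characteristic varieties and differential Galois theory.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The theta divisor of a nonhyperelliptic curve $C$ of genus $g$ is a sum of curves in two different ways,
\[
 \Theta \;=\; C+\cdots+C \;=\; (-C)+\cdots+(-C).
\]
Lie~\cite{Lie} and Wirtinger~\cite{Wirtinger} discovered that this property already forces the global geometry when it is imposed on an arbitrarily small analytic hypersurface in $\bbC^g$. Under a general position hypothesis, such a hypersurface is a piece of the theta divisor of a possibly singular curve, see~\cite{LittleAbel} and~\cite[sect.~4.4]{PP}.

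The same phenomenon occurs with summands of higher dimension. On a Jacobian one has $\Theta=W_d+W_{g-1-d}=-W_e-W_{g-1-e}$. For a smooth cubic threefold with Fano surface $S$, the difference map $S\times S\to\Theta$ has degree six~\cite{CG}, so near a general point the theta divisor is a sum of two surfaces in six ways. Kr\"amer~\cite{Kraemer} has shown that these theta divisors have no further summands, and Schreieder~\cite{SchreiederCurve} has characterized Jacobians by the existence of a curve summand. We refer to~\cite{CMPS,Chen,MP,SchreiederDec} for related work on the generic vanishing conjecture. All these results start from a given abelian variety. In this paper we show that, as for Lie and Wirtinger, neither the group nor the algebraicity has to be assumed: both are consequences of the local decompositions, whatever the dimensions of the summands.

\medskip

Let $V$ be a complex vector space of dimension $g$. By a {\em germ} we mean a germ of a complex submanifold of $V$. A {\em decomposition} $Z=X_1+\cdots+X_r$ consists of $r\geq 2$ germs of positive dimension such that addition gives an isomorphism $X_1\times\cdots\times X_r\to Z$. It has a {\em common refinement} with another decomposition $Z=Y_1+\cdots+Y_s$ if there is a decomposition $Z=\sum_{i,j}Z_{ij}$, now with points allowed as summands, such that $X_i=\sum_j Z_{ij}$ and $Y_j=\sum_i Z_{ij}$ up to translation.

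To exclude examples like the product of a theta divisor with an arbitrary germ, we need a local form of geometric nondegeneracy. Write $\langle W\rangle$ for the affine span of $W\subset V$. Borrowing a term from~\cite{BMZ}, we call a connected submanifold $W\subset X$ of positive dimension {\em anomalous} if
\[
 \dim\langle W\rangle-\dim W \;<\; g-\dim X.
\]
We say that $X$ is {\em nondegenerate} if the union of its anomalous submanifolds has measure zero in $X$. A curve is nondegenerate iff it spans $V$. Every smooth germ of a geometrically nondegenerate subvariety of an abelian variety is nondegenerate, see example~\ref{ex:ax}, so the notion covers all the summands mentioned above.

\begin{thm} \label{thm:main}
Let $Z\subset V$ be a germ of dimension less than $g$ with two decompositions
\[
 Z \;=\; X_1+\cdots+X_r \;=\; Y_1+\cdots+Y_s
\]
into nondegenerate summands. If they have no common refinement, then $Z$ is a hypersurface, and there is a connected commutative algebraic group $G$ with $\Lie(G)=V$ such that $\exp: V\to G$ sends each of the germs $Z$, $X_i$, $Y_j$ into an algebraic subvariety of the same dimension.
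\end{thm}

In particular $Z$ extends to a closed analytic hypersurface in $V$. If one summand is a piece of a subvariety of an abelian variety, then so are all the others (corollary~\ref{cor:abelian}). For the history of translation structures with summands of higher dimension see~\cite{LittleSchottky}. We are not aware of an earlier algebraization theorem for summands of arbitrary dimension.

When all summands are curves, Lie and Wirtinger also identify $G$ as a generalized Jacobian. We do not prove a corresponding classification. Theorem~\ref{thm:main} reduces the local analytic problem to the algebraic problem of summands of divisors in commutative algebraic groups, where we expect that only curves and cubic threefolds, possibly singular, will appear.

\medskip

For sums of curves one applies the converse of Abel's theorem to the $2g-2$ curves of tangent directions in $\bbP V$. In higher dimension the known converses~\cite{Griffiths,HP} do not apply, since they concern traces of forms of top degree over linear sections. Our relation is one between $1$-forms, and it is not a trace. For a cubic threefold, for instance, it involves only four of the $27$ lines on a hyperplane section. We prove a converse of a different kind.

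A {\em contact map} is a holomorphic map $x:U\to X$ from a connected open subset $U\subset V^*$ onto a submanifold $X\subset V$ such that each $\xi\in U$ vanishes on the tangent space $T_{x(\xi)}X$. Its {\em support function} is $h(\xi)=\langle\xi,x(\xi)\rangle$. Two contact maps on $U$ are {\em coprime} if no nonconstant holomorphic function on a connected open subset of $U$ is locally constant on the fibers of both. A function is {\em holonomic} if its derivatives span a finite dimensional vector space over the field of rational functions.

\begin{thm} \label{thm:abel}
Let $x_i:U\to X_i$ be pairwise coprime contact maps such that the sum $x_1+\cdots+x_N$ is constant. Then their support functions are holonomic. For each $i$ such that $X_i$ is nondegenerate of codimension at least two, the map $\xi\mapsto T_{x_i(\xi)}X_i$ from $U$ to the Grassmannian is algebraic.
\end{thm}

Here a holomorphic map is called algebraic if its graph lies in an algebraic variety of the same dimension. For curves the theorem says that the tangent directions lie on an algebraic curve. The triangles of lines on a cubic threefold give an example with three surfaces, which is the configuration studied by Blaschke and Walberer~\cite{BW}. Coprimality cannot be omitted, as the identity $(a-b)+(b-c)+(c-a)=0$ for three arbitrary curves shows.

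\medskip

In section~\ref{sec:reduction} we use second fundamental forms to show that two decompositions without a common refinement lead to coprime contact maps. The difficulty is then that the foliations defined by these maps may be transcendental, so the differential equations for the support functions are nonlinear. In section~\ref{sec:holonomic} we apply Gabber's involutivity theorem twice. Applied to the linearized equations, it shows that the support functions generate a differential field of finite transcendence degree. Applied to the derivations of that field, it shows that they are holonomic. In section~\ref{sec:galois} we let the differential Galois group deform the summands. It cannot move the branch locus of the Gauss map, and we deduce that it cannot move the tangent spaces either. The group $G$ is constructed in section~\ref{sec:group}.

Differential modules have been used for abelian relations of webs by H\'enaut~\cite{Henaut} and by Fazoli and Pereira~\cite{FP}. The idea of deducing algebraicity from chains of algebraic leaves is also familiar, see for instance~\cite{CCJ}.

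\section{Reduction to coprime contact maps} \label{sec:reduction}

We represent germs by small connected manifolds. By the identity theorem, the assertions of algebraicity and holonomicity in both theorems can be checked on any nonempty open subset. We will therefore shrink representatives and move base points without further comment.

\subsection{Gauss maps and contact loci}

For a submanifold $X\subset V$, let $\Lambda_X\subset X\times V^*$ be its conormal bundle and
\[
 \gamma:\quad \Lambda_X\;\longrightarrow\; V^*,\quad (x,\xi)\;\mapsto\;\xi
\]
the Gauss map. Source and target have dimension $g$, and the fiber over $\xi$ is the critical set of $\xi|_X$. For $(x,\xi)\in\Lambda_X$ let $\II_\xi$ be the Hessian of $\xi|_X$ at $x$, a symmetric bilinear form on $T_xX$. Its kernel is identified with the kernel of $d\gamma$. Hence the ramification locus of $\gamma$ is given by $\det\II_\xi=0$, and its components have codimension zero or one. We say that a component {\em dominates} $X$ if its projection to $X$ is generically submersive. The following is a variant of a classical fact on contact loci, compare~\cite{CC}.

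\begin{lem} \label{lem:contact}
Let $D\subset\Lambda_X$ be an irreducible component of the ramification locus, of codimension $c\in\{0,1\}$. For general $(x,\xi)\in D$, the germ $F$ at $x$ of the reduced critical set of $\xi|_X$ is smooth, and
\[
 \dim F\;\geq\;\dim\ker\II_\xi-c,
 \qquad
 \dim\langle F\rangle\;\leq\;\dim F+c.
\]
\end{lem}

{\em Proof.} Near a general point, $D$ is smooth and equal to the whole ramification locus, and $\gamma|_D$ has constant rank. Every nonisolated point of a fiber of $\gamma$ is a ramification point, so $F$ is a fiber of $\gamma|_D$. This gives the smoothness and the first inequality. Locally $B=\gamma(D)$ is a manifold of dimension $g-c-\dim F$. On $\Lambda_X$ we have $d\langle\xi,x\rangle=\langle d\xi,x\rangle$. So the function $\langle\xi,x\rangle$ on $D$ descends to a function $f$ on $B$, and every point of $F$, seen as a linear form on $V^*$, restricts to $df$ on $T_\xi B$. This condition defines an affine subspace of dimension $\dim F+c$. \qed

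\begin{cor} \label{cor:finite}
Let $X$ be nondegenerate of codimension at least two. If a component $D$ of the ramification locus dominates $X$, then a general point of $D$ is isolated in its fiber under $\gamma$.
\end{cor}

{\em Proof.} Otherwise the manifolds $F$ in lemma~\ref{lem:contact} are anomalous and cover an open subset of $X$. \qed

\begin{ex} \label{ex:ax}
Let $A$ be an abelian variety with $\Lie(A)=V$, and let $X\subset A$ be geometrically nondegenerate. This means that for every abelian subvariety $B\subset A$ the image of $X$ in $A/B$ has dimension $\min\{\dim X,\dim A/B\}$. Let $W$ be an anomalous submanifold of a germ of $X$, let $\overline W\subset A$ be its Zariski closure, and let $x+B$ be the smallest coset containing it. Ax's theorem~\cite{Ax} says that
\[
 \dim B-\dim\overline W\;\leq\;\dim\langle W\rangle-\dim W.
\]
Hence $\dim\overline W>\max\{0,\dim X+\dim B-g\}$, so $W$ lies in the proper closed subset of $X$ where the fiber dimension of $X\to A/B$ jumps. There are only countably many $B$, so the smooth germs of $X$ are nondegenerate.
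\end{ex}

\subsection{Commuting projectors}

A decomposition $Z=X_1+\cdots+X_r$ gives submersions $x_i:Z\to X_i$ whose sum is the inclusion $z:Z\to V$. It also gives a splitting $TZ=T_1\oplus\cdots\oplus T_r$ with $T_i=x_i^*TX_i$. The corresponding projectors $P_i$ satisfy $dx_i=P_i\,dz$. For $\xi\in V^*$ the function $\xi|_Z$ is the sum of the functions $\xi|_{X_i}$ in separate variables. So its critical set is the product of their critical sets, and the $P_i$ are self-adjoint for every form $\II_\xi$. For a second decomposition $Z=Y_1+\cdots+Y_s$ we use the notations $y_j$ and $Q_j$.

\begin{lem} \label{lem:refinement}
Two decompositions have a common refinement iff $P_iQ_j=Q_jP_i$ for all $i,j$.
\end{lem}

{\em Proof.} The condition is clearly necessary. Conversely, fix $P=P_i$ and $Q=Q_j$. For $a,b\in\{0,1\}$ let $E_{ab}\subset TZ$ be the subbundle where $P=a$ and $Q=b$. The six sums of two of these four bundles are the kernels of
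\[
 P,\quad 1-P,\quad Q,\quad 1-Q,\quad P-Q,\quad P+Q-1.
\]
Each of these operators is the differential of a map $Z\to V$, so all six sums are integrable. On each of them $PQ$ agrees with one of $0$, $P$, $Q$. Hence the $V$-valued form $PQ\,dz$ is closed on the leaves of all six foliations, and so it is closed. Write $P_iQ_j\,dz=dz_{ij}$. The maps $z_{ij}$ have constant rank, and their images form a common refinement. \qed

\begin{ex}
The projectors do not commute in the examples from the introduction. For a nonhyperelliptic Jacobian, any $g-1$ points of a general hyperplane section of the canonical curve are linearly independent. So the tangent space to the smallest of the four summands meets both tangent spaces of the other decomposition in zero. For a cubic threefold, the tangent planes in the six decompositions are the pairs of lines $(a_i,b_i)$ of a double six. Here $a_1$ is disjoint from $a_2$ and meets $b_2$ in only one point.
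\end{ex}

\subsection{A rigidity property}

The next result will be used three times: for $Z$ itself, for submanifolds of $Z$, and for a lift of $Z$ to a larger vector space.

\begin{prop} \label{prop:rigid}
Let $Z=X_1+\cdots+X_r\subset V$ have dimension less than $g$ and nondegenerate summands. Let $\pi:V'\to V$ be a linear map, and let
\[
 Z'\;=\;X_1'+\cdots+X_r'\;=\;Y_1'+\cdots+Y_s'\;\subset\;V'
\]
be two decompositions in which points are allowed as summands. Assume that
\begin{enumerate}
\item the projectors of the two decompositions of $Z'$ do not all commute,
\item $\pi$ embeds each $X_i'$ into $X_i$,
\item for almost all $z'\in Z'$, none of the points $\pi(x_i'(z'))\in X_i$ lies on an anomalous submanifold.
\end{enumerate}
Then $\dim Z'=\dim Z=g-1$ and $\dim\langle Z'\rangle\leq g$, and the Gauss map of $Z'$ is generically \'etale.
\end{prop}

{\em Proof.} We first find a component $D\subset\Lambda_{Z'}$ of the ramification locus, of codimension $c$, which dominates $Z'$ and on which $\dim\ker\II_\xi>c$. If the Gauss map is not generically \'etale, we take $D=\Lambda_{Z'}$.

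Otherwise let $N$ be the conormal space at a general point, and choose $\xi\in N$ with $\II_\xi$ nondegenerate. Denote the projectors for $Z'$ again by $P_i$ and $Q_j$. By (1) there are indices $a\neq b$ and $j$ with $P_bQ_jP_a\neq 0$. For any $\eta\in N$ the endomorphism $\II_\xi^{-1}\II_\eta$ commutes with all the projectors, because they are self-adjoint for both forms. Its restrictions to $T_a$ and $T_b$ are therefore intertwined by a nonzero map, so they have a common eigenvalue $\lambda$. Then
\[
 \dim\ker\II_{\eta-\lambda\xi}\;\geq\;2.
\]
Thus the locus in $N$ where the corank is at least two surjects onto $N/\bbC\xi$. As the point of $Z'$ was general, the corresponding locus in $\Lambda_{Z'}$ has a dominating component of codimension one, which we take as $D$.

Now apply lemma~\ref{lem:contact} at a general point of $D$ above a point $z'$ as in (3). We get a smooth critical set $F$ of positive dimension. It is the product of critical sets $F_i\subset X_i'$, which must be smooth as well. Choose $i$ with $\dim F_i>0$. The manifold $\pi(F_i)$ is not anomalous in $X_i$, and its span has dimension at most $\dim\langle F\rangle\leq\dim F+c$. Therefore
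\[
 g-\dim X_i
 \;\leq\; c+\sum_{l\neq i}\dim F_l
 \;\leq\; 1+\sum_{l\neq i}\dim X_l
 \;\leq\; g-\dim X_i.
\]
So $c=1$, $\dim Z=g-1$, and $\dim F_l=\dim X_l>0$ for all $l\neq i$. Repeating the argument with one of these indices gives $\dim F_i=\dim X_i$ too. Hence $F$ is open in $Z'$ and has dimension $g-1$, and all claims follow. \qed

\subsection{Coprimality}

A contact map $x:U\to X$ is the same thing as a local inverse of the Gauss map. It is a submersion, the form $\II_\xi$ at $x(\xi)$ is nondegenerate, and the fibers of $x$ are open subsets of conormal spaces. Since $\langle\xi,dx\rangle=0$, the support function satisfies $dh=x$. Its Hessian
\[
 S\;=\;dx:\quad V^*\;\longrightarrow\; V
\]
is symmetric, with image the tangent space and kernel the conormal space at $x(\xi)$. By the Frobenius theorem, two contact maps are coprime iff the vector fields tangent to their fibers generate the whole tangent space under Lie brackets at a general point.

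\begin{cor} \label{cor:coprime}
Let $Z=\sum X_i=\sum Y_j$ be two decompositions without a common refinement, where $\dim Z<g$ and the $X_i$ are nondegenerate. Then $Z$ is a hypersurface. After moving the base point, there are pairwise coprime contact maps $x_i:U\to X_i$ and $y_j:U\to Y_j$ with
\[
 x_1+\cdots+x_r\;=\;y_1+\cdots+y_s,
\]
and this sum is a contact map onto $Z$.
\end{cor}

{\em Proof.} By lemma~\ref{lem:refinement} we can apply proposition~\ref{prop:rigid} with $Z'=Z$. So $Z$ is a hypersurface whose Gauss map is generically \'etale. After shrinking we may assume that there is a contact map $U\to Z$ and that the projectors fail to commute at every point. Composing with the projections to the summands gives the required contact maps, and it is enough to check coprimality on $Z$.

For two summands of the same decomposition this is clear. Suppose that the fibers of $x_i$ and $y_j$ generate a foliation of positive codimension on some open subset of $Z$, and let $Z'$ be a leaf. Its tangent bundle contains $\ker P_i$ and $\ker Q_j$, so it is stable under all the projectors. Hence $Z'$ inherits two decompositions.

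If their projectors commuted, then each $Q_m$ would preserve $T_l$ for all $l\neq i$. By self-adjointness it would also preserve $T_i$, which is the orthogonal complement of their sum. This contradicts our assumption, so condition (1) of proposition~\ref{prop:rigid} holds. Condition (3) holds for almost every leaf by Fubini's theorem. The proposition then gives $\dim Z'=\dim Z$, which is absurd. \qed

\section{Holonomic support functions} \label{sec:holonomic}

In this section no nondegeneracy is needed. Let $K=\bbC(\xi_1,\dots,\xi_g)$ be the field of rational functions on $V^*$, and let $\scrM\supset K$ be the field of meromorphic functions on $U$. A {\em differential subfield} of $\scrM$ is a subfield that contains $K$ and is stable under the derivations $\partial_\nu=\partial/\partial\xi_\nu$.

\subsection{A finiteness criterion}

Let $F$ be any field of characteristic zero with commuting derivations $D_1,\dots,D_n$. Let $\scrD=F[D_1,\dots,D_n]$ be the ring of differential operators and $\scrT=\bigoplus_\nu FD_\nu$ the Lie algebra of vector fields. We say that two subspaces {\em generate} $\scrT$ if no proper $F$-subspace closed under Lie brackets contains both.

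\begin{lem} \label{lem:gabber}
Let $\scrF_1,\dots,\scrF_N\subset\scrT$ be $F$-subspaces any two of which generate $\scrT$. Let $m_1,\dots,m_N$ be elements of a $\scrD$-module with $m_1+\cdots+m_N=0$. Assume that each $m_i$ is an $F$-linear combination of elements annihilated by $\scrF_i$. Then $\dim_F\scrD m_i<\infty$ for all $i$.
\end{lem}

{\em Proof.} For the order filtration, $\gr\scrD$ is the symmetric algebra of $\scrT$ over $F$. The module $\scrD m_i$ is contained in a finite sum of quotients of $\scrD/\scrD\scrF_i$. So its characteristic variety lies in the linear subspace $\scrF_i^\perp\subset\operatorname{Spec}(\gr\scrD)$. We also have $\scrD m_i\subset\sum_{j\neq i}\scrD m_j$. Hence the prime ideal $\mathfrak p$ of any irreducible component of $\Char(\scrD m_i)$ contains both $\scrF_i$ and some $\scrF_j$ with $j\neq i$.

Gabber's theorem~\cite[th.~I]{Gabber} applies to any filtered ring whose graded ring is a commutative Noetherian $\mathbb Q$-algebra. It says that the radical ideal $J$ of the characteristic variety of a finitely generated module is closed under the Poisson bracket. The same is then true for the minimal prime $\mathfrak p\supset J$. Indeed, for $a,b\in\mathfrak p$ there is $u\notin\mathfrak p$ with $ua,ub\in J$, and $\{ua,ub\}\equiv u^2\{a,b\}$ modulo $\mathfrak p$.

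On $\scrT$ the Poisson bracket is the Lie bracket, so $\mathfrak p\supset\scrT$. The characteristic variety is therefore contained in the origin, which proves the claim. \qed

\subsection{Functions that are algebraic along the fibers}

Let $x:U\to X$ be a contact map, where $X$ is small enough to have coordinates $t_1,\dots,t_k$. We view meromorphic functions on $X$ as elements of $\scrM$, and we denote by $\scrM_x\subset\scrM$ the field that they generate over $K$. It contains the support function. Differentiating the identities $\langle\xi,\partial x/\partial t_a\rangle=0$ gives
\[
 \sum_{b}\Bigl\langle\xi,\frac{\partial^2x}{\partial t_a\partial t_b}\Bigr\rangle\,\partial_\nu t_b\;=\;-\frac{\partial x^\nu}{\partial t_a},
\]
where $x^1,\dots,x^g$ are the components of $x$. The matrix on the left is $\II_\xi$, which is invertible. So $\scrM_x$ is a differential subfield. Its elements restrict to rational functions on a general fiber of $x$.

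We will use the algebraic part of a foliation. Let $\scrG$ be an algebraic foliation on an irreducible complex variety $W$. Then there is a dominant rational map
\begin{equation} \label{eq:q}
 q:\quad W\;\dashrightarrow\; W'
\end{equation}
whose general fibers are tangent to $\scrG$, and which contracts every irreducible algebraic subvariety tangent to $\scrG$ through a very general point. This follows by applying~\cite[sect.~2.3, lemma~2.4]{LPT} repeatedly.

\begin{lem} \label{lem:separate}
Let $x$ and $y$ be coprime contact maps. Let $F\subset\scrM$ be a differential subfield that is finitely generated as a field over $K$. If all elements of $F$ are algebraic over both $\scrM_x$ and $\scrM_y$, then $F$ is algebraic over $K$.
\end{lem}

{\em Proof.} Let $W\to V^*$ be a variety with function field $F$. The $\partial_\nu$ define a foliation $\scrG$ of rank $g$ on $W$. After shrinking $U$, the inclusion $F\subset\scrM$ gives a holomorphic section $\sigma:U\to W$ which is tangent to $\scrG$ and has Zariski dense image. In particular $\sigma$ sends very general points to very general points.

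By assumption $\sigma$ is algebraic on a general fiber of $x$. Such a fiber is open in a linear space, so its image is an open piece of an algebraic subvariety tangent to $\scrG$. The same holds for $y$. With $q$ as in~\eqref{eq:q}, it follows that $q\circ\sigma$ is locally constant on the fibers of both maps, hence constant. So $W'$ is a point, $W$ is tangent to $\scrG$, and $\dim W=g$. \qed

\subsection{From nonlinear to linear equations}

Let $x_1,\dots,x_N$ be pairwise coprime contact maps with constant sum. After translating one of them, we may assume that their support functions satisfy
\[
 h_1+\cdots+h_N\;=\;0.
\]
Let $F_i\subset\scrM_{x_i}$ be the differential subfield generated by $h_i$.

\begin{prop} \label{prop:fg}
Each $F_i$ is finitely generated as a field over $K$.
\end{prop}

{\em Proof.} Let $\delta:\scrM\to\Omega_{\scrM/K}$ be the universal derivation to the module of K\"ahler differentials. The $\partial_\nu$ preserve $K$, so the rule
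\[
 \partial_\nu(f\,\delta e)\;=\;\partial_\nu f\cdot\delta e+f\,\delta(\partial_\nu e)
\]
makes $\Omega_{\scrM/K}$ a module over $\scrD=\scrM[\partial_1,\dots,\partial_g]$. We have $\sum_i\delta h_i=0$.

Fix one of the contact maps $x:U\to X$, with support function $h$. For a holomorphic function $e$ on $X$, put $e_a=\partial e/\partial t_a$ and
\[
 \theta(e)\;=\;\delta e-\sum_a e_a\,\delta t_a.
\]
From $\partial_\nu e=\sum_a e_a\,\partial_\nu t_a$ and the symmetry of second derivatives one gets
\[
 \partial_\nu\theta(e)\;=\;\sum_a(\partial_\nu t_a)\,\theta(e_a).
\]
So $\theta(e)$ is annihilated by all vector fields tangent to the fibers of $x$. On the other hand, $\delta\xi_\nu=0$ and $\langle\xi,\partial x/\partial t_a\rangle=0$ imply
\[
 \delta h\;=\;\sum_\nu\xi_\nu\,\delta x^\nu\;=\;\sum_\nu\xi_\nu\,\theta(x^\nu).
\]
Lemma~\ref{lem:gabber} now shows that each $\scrD\,\delta h_i$ has finite dimension over $\scrM$. This module is spanned by the differentials of the derivatives of $h_i$, so its dimension is the transcendence degree of $F_i$ over $K$.

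Finally, consider the subfield of $F_i$ generated over $K$ by $h_i$, a transcendence basis, and the first derivatives of that basis. Differentiating minimal polynomials shows that it is stable under the $\partial_\nu$. Hence it is equal to $F_i$. \qed

\begin{thm} \label{thm:holonomic}
The support functions $h_1,\dots,h_N$ are holonomic.
\end{thm}

{\em Proof.} The compositum $F=F_1\cdots F_N$ is finitely generated over $K$. A transcendence basis gives commuting derivations $D_1,\dots,D_n$ that form a basis of $\scrT=\Der(F/K)$. Put $\scrF_i=\Der(F/F_i)$.

We claim that $\scrF_i$ and $\scrF_j$ generate $\scrT$ for $i\neq j$. Let $\scrG$ be the foliation that they generate on a complex variety $W$ with function field $F$, and let $q$ be as in~\eqref{eq:q}. The rational maps from $W$ to models of $F_i$ and $F_j$ have fibers tangent to $\scrG$, so $q$ contracts the components of their very general fibers. Hence $\bbC(W')$ lies in the field $F'$ of all elements of $F$ that are algebraic over both $F_i$ and $F_j$. This is a finitely generated differential subfield, so it is algebraic over $K$ by lemma~\ref{lem:separate}. Since the fibers of $q$ are tangent to $\scrG$, we obtain
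\[
 \scrG\;\supset\;\Der(F/\bbC(W'))\;\supset\;\Der(F/F')\;=\;\scrT,
\]
as claimed.

Now put $\scrD=F[D_1,\dots,D_n]$. Let $M$ be the $\scrD$-module with generators $m_1,\dots,m_N$ and relations $\scrF_i\,m_i=0$ and $\sum_i m_i=0$. By lemma~\ref{lem:gabber} it has finite dimension over $F$. So $\operatorname{Hom}_\scrD(M,F)$ has finite dimension over the field of constants of the $D_\nu$, which is a finite extension of $K$. The $K$-vector space
\[
 R\;=\;\bigl\{(f_1,\dots,f_N)\in F_1\times\cdots\times F_N \mid f_1+\cdots+f_N=0\bigr\}
\]
embeds in $\operatorname{Hom}_\scrD(M,F)$ via $m_i\mapsto f_i$, so it has finite dimension. It contains $(h_1,\dots,h_N)$ and is stable under the original derivations $\partial_\nu$. \qed

\section{The differential Galois group} \label{sec:galois}

We now use the linear differential equations to deform a summand, and we show that the deformation keeps its tangent spaces fixed.

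\subsection{Picard-Vessiot theory} \label{subsec:pv}

The derivatives of finitely many holonomic functions span a finite dimensional $K[\partial_1,\dots,\partial_g]$-module. It defines an integrable connection on the complement of an algebraic hypersurface $\Sigma\subset V^*$. We choose $\Sigma$ so that the given functions correspond to regular sections, and we shrink $U$ to a ball disjoint from $\Sigma$. The solutions on $U$ generate a Picard-Vessiot extension $L\subset\scrM$ of $K$. Let $\Gamma=\Gal(L/K)$ be its differential Galois group. We need the following standard facts~\cite[ch.~1 and app.~D]{vdPS}.

The Lie algebra of $\Gamma$ acts on $L$ by $K$-linear derivations that commute with the $\partial_\nu$. For a differential subfield $F\subset L$, an element is algebraic over $F$ iff it is annihilated by $\Lie(\Gal(L/F))$. If $h$ is one of the given functions and $A\in\Lie(\Gamma)$, then
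\begin{equation} \label{eq:orbit}
 h^s\;=\;\exp(sA)\,h\;=\;\sum_{j}c_j(s)\,f_j \qquad (s\in\bbC)
\end{equation}
is a finite sum in which the $c_j$ are entire functions and the $f_j$ continue analytically along every path in $V^*\setminus\Sigma$.

\subsection{Deformations of a summand}

Let $x:U\to X$ be a contact map whose support function $h$ is among the given holonomic functions, and let $S$ be its Hessian.

\begin{prop} \label{prop:parallel}
Assume that $X$ is nondegenerate of codimension at least two. Then for every $A\in\Lie(\Gamma)$ the symmetric matrix $AS$, obtained by applying $A$ to the entries of $S$, satisfies
\[
 \ker(S)\;\subset\;\ker(AS),
 \qquad
 \operatorname{im}(AS)\;\subset\;\operatorname{im}(S).
\]
\end{prop}

{\em Proof.} The two inclusions are equivalent by symmetry. Since $AS$ is the differential of $\varphi=d(Ah):U\to V$, we must show that $\varphi$ is locally constant on the fibers of $x$.

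Put $k=\dim X$ and $x^s=dh^s$ with $h^s$ as in~\eqref{eq:orbit}. The Galois group preserves differential polynomial identities over $K$. So $\langle\xi,dx^s\rangle=0$, and $x^s$ has rank at most $k$. Near a chosen point of $U$ and for $s$ in a small disk $\bbD$, the rank is exactly $k$. Let $\Delta\subset U$ be a small $k$-dimensional polydisk through this point, transversal to the fibers of $x$. Then $\iota_s=x^s|_\Delta$ is a holomorphic family of embeddings, and we may assume $X=\iota_0(\Delta)$. By the constant rank theorem, $x^s$ is locally a contact map to $\iota_s(\Delta)$. The conormal bundles of these manifolds form a vector bundle
\[
 \Lambda\;=\;\{(t,\xi,s)\in\Delta\times V^*\times\bbD \mid t \textnormal{ is a critical point of } \xi\circ\iota_s\}
\]
over $\Delta\times\bbD$, with a Gauss map $\gamma:\Lambda\to V^*\times\bbD$. Its fiber over $s=0$ is $\Lambda_X$.

Let $\Lambda_X^\circ\subset\Lambda_X$ be the set where $\II_\xi$ is nondegenerate and $\xi\notin\Sigma$. It is the complement of a proper analytic subset, so it is connected. On a neighborhood in $\Lambda$ of one of its points we have
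\begin{equation} \label{eq:branch}
 \iota_s(t)\;=\;dh^s(\xi).
\end{equation}
By analytic continuation along paths in $\Lambda_X^\circ$, the same identity holds near each of its points for a suitable branch of~\eqref{eq:orbit}.

Near such a point we can write $t$ as a function of $(\xi,s)$ and differentiate the left hand side at $s=0$. With $n=\partial\iota_s/\partial s|_{s=0}$ the result is
\[
 \varphi(t,\xi)\;=\;n(t)-d\iota_0\bigl(\II_\xi^{-1}\langle\xi,dn\rangle\bigr).
\]
This formula extends $\varphi$ to a meromorphic map on $\Lambda_X$. It is homogeneous of degree zero in $\xi$, and its poles lie in the ramification locus.

We claim that $\varphi$ is bounded near any point $p\in\Lambda_X$ that is isolated in its Gauss fiber. Such a point has a neighborhood $\Lambda'\subset\Lambda$ which is a finite branched cover of a product $U'\times\bbD'$, where $\bbD'$ is a disk of some radius $\rho$ around zero. Let $\ell$ be a linear form on $V$. We may assume $|\ell(\iota_s(t))|\leq C$ on $\Lambda'$. The characteristic polynomial of this function on the cover is a monic polynomial with holomorphic coefficients on $U'\times\bbD'$, and all its roots are bounded by $C$.

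Fix $(t,\xi)\in\Lambda'\cap\Lambda_X^\circ$ and take the branch in~\eqref{eq:branch} at this point. The entire function $s\mapsto\ell(dh^s(\xi))$ is a root of the characteristic polynomial for small $s$, hence for all $s\in\bbD'$. So it is bounded by $C$ on $\bbD'$, and Cauchy's estimate gives $|\ell(\varphi(t,\xi))|\leq C/\rho$. This proves the claim.

By corollary~\ref{cor:finite}, no component of the polar divisor of $\varphi$ dominates $X$. So for general $t$ the map $\varphi(t,-)$ is holomorphic on the whole conormal space. Being homogeneous of degree zero, it is constant. \qed

\subsection{Proof of the converse of Abel's theorem}

The first assertion of theorem~\ref{thm:abel} is theorem~\ref{thm:holonomic}. For the second, proposition~\ref{prop:parallel} says that the subspace $\operatorname{im}(S)\subset V\otimes_\bbC L$ is stable under $\Lie(\Gamma)$. Hence the ratios of its Pl\"ucker coordinates are annihilated by $\Lie(\Gamma)$, so they are algebraic over $K$. \qed

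\section{Construction of the algebraic group} \label{sec:group}

We now return to the situation of theorem~\ref{thm:main}. By corollary~\ref{cor:coprime} the germ $Z$ is a hypersurface, and we have pairwise coprime contact maps $x_i$ and $y_j$. Denote their differentials by $S_i$ and $S_j'$, so that
\begin{equation} \label{eq:hessians}
 S_1+\cdots+S_r\;=\;S_1'+\cdots+S_s'.
\end{equation}
Theorem~\ref{thm:holonomic}, applied to the maps $x_i$ and $-y_j$, shows that all the support functions are holonomic. Let $L$ be the Picard-Vessiot extension attached to them in section~\ref{subsec:pv}.

\subsection{Algebraic Hessians}

The summands of one decomposition vary independently of each other. This allows us to go beyond theorem~\ref{thm:abel}.

\begin{prop} \label{prop:hessians}
The entries of all $S_i$ and $S_j'$ are algebraic functions.
\end{prop}

{\em Proof.} By symmetry it suffices to treat $S_1$. The sum $x=x_2+\cdots+x_r$ is a contact map, and it is coprime to $x_1$ because $Z$ is the product of their images. Let $F\subset L$ be the differential subfield generated by the entries of $S_2,\dots,S_r$. Then $F\subset\scrM_x$.

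Take any $A\in\Lie(\Gal(L/F))$. From~\eqref{eq:hessians} we get
\[
 AS_1\;=\;AS_1'+\cdots+AS_s'.
\]
By proposition~\ref{prop:parallel}, the left hand side vanishes on $\ker(S_1)$, and $AS_j'$ takes values in the tangent space to $Y_j$. The sum of these tangent spaces is direct, so each $AS_j'$ vanishes on $\ker(S_1)$. It also vanishes on $\ker(S_j')$. Hence the map $Ay_j:U\to V$, whose differential is $AS_j'$, is locally constant on the fibers of both $x_1$ and $y_j$. By coprimality it is constant. Thus $AS_j'=0$ for all $j$, and so $AS_1=0$.

It follows that the differential subfield of $L$ generated by the entries of $S_1$ is algebraic over $F\subset\scrM_x$. It is finitely generated and contained in $\scrM_{x_1}$, so lemma~\ref{lem:separate} applies. \qed

\subsection{Closed forms and commutative groups}

For a map $a$ to a commutative algebraic group $G$, we view $da$ as a $1$-form with values in $\Lie(G)$. The following is well known, see~\cite{FW}.

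\begin{lem} \label{lem:albanese}
Let $\omega$ be a closed regular $V$-valued $1$-form on a smooth connected affine variety $W$. Then there are a connected commutative algebraic group $G$, a morphism $\alpha:W\to G$ and a linear map $\pi:\Lie(G)\to V$ with $\omega=\pi\circ d\alpha$.
\end{lem}

{\em Proof.} The quasi-Albanese map from $W$ to a semiabelian variety $B$ induces an isomorphism on $H^1(-,\bbC)$. Since $W$ is affine, it lifts to a morphism $\alpha_0$ to the universal vector extension $B^\natural$. The invariant forms on $B^\natural$ represent all classes in $H^1(B,\bbC)$. By Grothendieck's comparison theorem, $\omega=\pi_0\circ d\alpha_0+df$ for some linear map $\pi_0$ and some morphism $f:W\to V$. Take $G=B^\natural\times V$ and $\alpha=(\alpha_0,f)$. \qed

\begin{lem} \label{lem:generate}
Let $a:U\to G$ be an algebraic map to a commutative algebraic group whose image contains zero. Then the Zariski closure of $a(U)$ generates a connected algebraic subgroup whose Lie algebra is spanned by the values of $da$.
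\end{lem}

{\em Proof.} The Zariski closure $Y$ is irreducible, and $a(U)$ contains an open piece of it. So the tangent spaces to the smooth locus of $Y$ have the same span as the values of $da$. The generated subgroup is the image of a sum map $Y^m\times(-Y)^m\to G$ for large $m$, and the claim follows from generic smoothness. \qed

\subsection{Proof of the main theorem}

By proposition~\ref{prop:hessians} we may assume that $U$ is an open subset of a smooth affine variety $W$, \'etale over $V^*$, on which all the Hessians are regular. Fix $\xi_0\in U$, and translate the germs so that $x_i(\xi_0)=y_j(\xi_0)=0$.

Let $E_i\subset V^*$ be an affine subspace through $\xi_0$ complementary to $\ker S_i(\xi_0)$. Let $W_i\subset W$ be the component of its preimage that contains $\xi_0$. Then $x_i$ identifies a neighborhood of $\xi_0$ in $W_i$ with $X_i$, and $dx_i=S_i\,d\xi$ is a closed regular form on $W_i$. Lemma~\ref{lem:albanese} provides $\alpha_i:W_i\to G_i$ and $\pi_i:\Lie(G_i)\to V$, and we may assume $\alpha_i(\xi_0)=0$.

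After shrinking $U$, let $p_i:U\to W_i$ send $\xi$ to the point where the linear space $\ker S_i(\xi)$ meets $E_i$. This map is algebraic, and $x_i\circ p_i=x_i$. So
\[
 a_i\;=\;\alpha_i\circ p_i:\quad U\;\longrightarrow\; G_i
\]
is an algebraic map which factors through $x_i$ and satisfies $\pi_i\circ da_i=dx_i$. In the same way we obtain algebraic maps $b_j$ from the contact maps $y_j$.

View all these maps as maps to the product of their target groups, and let $\widetilde G$ be the algebraic subgroup that they generate. The linear maps add up to $\pi:\Lie(\widetilde G)\to V$, and
\[
 \pi\circ d\Bigl(\sum_i a_i-\sum_j b_j\Bigr)\;=\;\sum_i dx_i-\sum_j dy_j\;=\;0.
\]
By lemma~\ref{lem:generate}, the map $\sum a_i-\sum b_j$ generates an algebraic subgroup $H$ with $\Lie(H)\subset\ker(\pi)$. Put
\[
 G\;=\;\widetilde G/H,\qquad V'\;=\;\Lie(G).
\]
Then $\pi$ factors through $V'$, and $\sum a_i=\sum b_j$ as maps to $G$.

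Let $X_i',Y_j'\subset V'$ be the images of $\log a_i$ and $\log b_j$. These germs are mapped isomorphically onto $X_i$ and $Y_j$ by $\pi$. They form two decompositions
\[
 Z'\;=\;X_1'+\cdots+X_r'\;=\;Y_1'+\cdots+Y_s'
\]
which lift those of $Z$, so their projectors do not all commute. By lemma~\ref{lem:generate} the germ $Z'$ spans $V'$. Proposition~\ref{prop:rigid} now gives $\dim V'\leq g$. On the other hand $\pi$ is surjective, because the nondegenerate germ $X_1$ spans $V$. Hence $\pi$ identifies $\Lie(G)$ with $V$.

Under this identification $\exp(X_i)$ lies in the image of $W_i$, which has dimension $\dim X_i$. The same holds for the $Y_j$, and $\exp(Z)$ lies in the image of $W_1\times\cdots\times W_r$. This proves theorem~\ref{thm:main}. \qed

\medskip

A single summand determines the group up to isogeny, which leads back to the setting of~\cite{Kraemer}.

\begin{cor} \label{cor:abelian}
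In the situation of theorem~\ref{thm:main}, let $A$ be an abelian variety with $\Lie(A)=V$. If one of the summands is a germ of an algebraic subvariety of $A$, then so are $Z$ and all the other summands.
\end{cor}

{\em Proof.} Say the summand is $X_1$. The maps $\exp_A\circ\, x_1$ and $\exp_G\circ\, x_1$ come from local inverses of Gauss maps of algebraic subvarieties, so they are algebraic. After a translation, lemma~\ref{lem:generate} shows that together they generate an algebraic subgroup of $A\times G$ whose Lie algebra is the diagonal in $V\oplus V$. Both projections from this subgroup are isogenies. So a germ is algebraic in $G$ iff it is algebraic in $A$. \qed

\begin{thebibliography}{99}

\bibitem{Ax}
Ax, J., \emph{Some topics in differential algebraic geometry I: Analytic subgroups of algebraic groups}, Amer. J. Math. \textbf{94} (1972), 1195--1204.

\bibitem{BW}
Blaschke, W. and Walberer, P., \emph{Die Kurven-3-Gewebe h\"ochsten Ranges im $R_3$}, Abh. Math. Sem. Univ. Hamburg \textbf{10} (1934), 180--200.

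\bibitem{BMZ}
Bombieri, E., Masser, D. and Zannier, U., \emph{Anomalous subvarieties: structure theorems and applications}, Int. Math. Res. Notices (2007), no.~19.

\bibitem{CMPS}
Casalaina-Martin, S., Popa, M. and Schreieder, S., \emph{Generic vanishing and minimal cohomology classes on abelian fivefolds}, J. Alg. Geom. \textbf{27} (2018), 553--581.

\bibitem{CCJ}
Cecil, T., Chi, Q.-S. and Jensen, G., \emph{On Kuiper's question whether taut submanifolds are algebraic}, Pacific J. Math. \textbf{234} (2008), 229--247.

\bibitem{Chen}
Chen, Y., \emph{Generic vanishing subschemes of codimension three}, \url{arXiv:2609.15391}.

\bibitem{CC}
Chiantini, L. and Ciliberto, C., \emph{Weakly defective varieties}, Trans. Amer. Math. Soc. \textbf{354} (2002), 151--178.

\bibitem{CG}
Clemens, C. H. and Griffiths, P. A., \emph{The intermediate Jacobian of the cubic threefold}, Annals of Math. \textbf{95} (1972), 281--356.

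\bibitem{FW}
Faltings, G. and W\"ustholz, G., \emph{Einbettungen kommutativer algebraischer Gruppen und einige ihrer Eigenschaften}, J. Reine Angew. Math. \textbf{354} (1984), 175--205.

\bibitem{FP}
Fazoli, G. and Pereira, J. V., \emph{Abelian relations are Liouvillian}, \url{arXiv:2609.21007}.

\bibitem{Gabber}
Gabber, O., \emph{The integrability of the characteristic variety}, Amer. J. Math. \textbf{103} (1981), 445--468.

\bibitem{Griffiths}
Griffiths, P. A., \emph{Variations on a theorem of Abel}, Invent. Math. \textbf{35} (1976), 321--390.

\bibitem{Henaut}
H\'enaut, A., \emph{Syst\`emes diff\'erentiels, nombre de Castelnuovo et rang des tissus de $\bbC^n$}, Publ. Res. Inst. Math. Sci. \textbf{31} (1995), 703--720.

\bibitem{HP}
Henkin, G. and Passare, M., \emph{Abelian differentials on singular varieties and variations on a theorem of Lie-Griffiths}, Invent. Math. \textbf{135} (1999), 297--328.

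\bibitem{Kraemer}
Kr\"amer, T., \emph{Summands of theta divisors on Jacobians}, \url{arXiv:1811.01072}.

\bibitem{Lie}
Lie, S., \emph{Bestimmung aller Fl\"achen, die in mehrfacher Weise durch Translationsbewegung einer Kurve erzeugt werden}, Arch. Math. Naturvid. \textbf{7} (1882), 155--176.

\bibitem{LittleAbel}
Little, J., \emph{Translation manifolds and the converse of Abel's theorem}, Compositio Math. \textbf{49} (1983), 147--171.

\bibitem{LittleSchottky}
Little, J., \emph{Translation manifolds and the Schottky problem}, Theta functions, Bowdoin 1987, Proc. Sympos. Pure Math., vol.~49, part~1, Amer. Math. Soc., 1989, pp.~517--529.

\bibitem{LPT}
Loray, F., Pereira, J. V. and Touzet, F., \emph{Singular foliations with trivial canonical class}, Invent. Math. \textbf{213} (2018), 1327--1380.

\bibitem{MP}
Meng, F. and Popa, M., \emph{The generic vanishing conjecture and singularities of theta divisors}, \url{arXiv:2611.24361}.

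\bibitem{PP}
Pereira, J. V. and Pirio, L., \emph{An invitation to web geometry}, \url{arXiv:1107.0595}.

\bibitem{vdPS}
van der Put, M. and Singer, M. F., \emph{Galois theory of linear differential equations}, Grundlehren Math. Wiss., vol.~328, Springer, 2003.

\bibitem{SchreiederCurve}
Schreieder, S., \emph{Theta divisors with curve summands and the Schottky problem}, Math. Annalen \textbf{365} (2016), 1017--1039.

\bibitem{SchreiederDec}
Schreieder, S., \emph{Decomposable theta divisors and generic vanishing}, Int. Math. Res. Notices (2017), no.~16, 4984--5009.

\bibitem{Wirtinger}
Wirtinger, W., \emph{Lies Translationsmannigfaltigkeiten und Abelsche Integrale}, Monatsh. Math. Phys. \textbf{46} (1938), 384--431.

\end{thebibliography}

\end{document}
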